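\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\GG}{\mathcal G}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bg}{\mathbf g}
\newcommand{\mg}{\mathfrak m}
\def\D{\mathrm d}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Linear response for lattices of piecewise expanding maps]{Weak coupling restores linear response in lattices of piecewise expanding maps}
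\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We place a copy of a (stably mixing) piecewise expanding unimodal map $f_t$ at each site of $\bZ^d$, $d\ge1$, and we couple nearest neighbours diffusively, with strength $\ve$. For $\ve=0$, linear response is known to fail in transversal families. We show that it holds for every small $\ve>0$, at every parameter, and for every perturbation: The SRB average of any continuous local observable is a $C^1$ function of $(t,\ve)$, and for $C^1$ observables its derivatives are given by Ruelle's formula, which converges absolutely. If $d\ge2$, the susceptibility function is holomorphic in a disc of radius larger than one. The results apply in particular to the diffusively coupled lattice of tent maps with any slope in $(\sqrt2,2)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Linear response in low and in high dimension}

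Let $(T_t)$ be a family of chaotic maps with SRB measures $\mu_t$. Linear response is the statement that $\RR_\phi(t)=\int\phi\,\D\mu_t$ is differentiable, and that its derivative is the value at $z=1$ of the susceptibility function
\begin{equation}\label{susc}
\Psi_\phi(z)=\sum_{n=0}^\infty z^n\int D(\phi\circ T_t^n)(T_tx)\cdot\partial_tT_t(x)\,\D\mu_t(x)\,.
\end{equation}
For smooth uniformly hyperbolic attractors, this is a theorem of Ruelle \cite{Ru97}.

The statement is false in the simplest families with bifurcations (see the survey \cite{B14}). For piecewise expanding unimodal maps, Keller's \cite{Ke} modulus of continuity $|t\log|t||$ cannot be improved \cite{B07}. Baladi and Smania \cite{BS} proved differentiability when the perturbation is horizontal, that is, tangent to the topological class, which is a condition of codimension one. For transversal families and observables with nonzero variance, de Lima and Smania \cite{dLS} showed that $\RR_\phi$ is not Lipschitz on any set of positive measure. Generically, the unit circle is a natural boundary for $\Psi_\phi$ \cite{BMS}. In the quadratic family the response is rougher still \cite{BBS}. Aspenberg, Baladi, Lepp\"anen, and Persson \cite{ABLP} found a substitute for \eqref{susc} in the piecewise expanding case: For each $\eta<1$, a fractional susceptibility function converges beyond the unit circle and computes the Marchaud derivative of order $\eta$ of $\RR_\phi$. Their passage to $\eta=1$ requires horizontality.

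Formula \eqref{susc} is nevertheless used routinely for physical systems which are far from structurally stable, in the spirit of the chaotic hypothesis of Gallavotti and Cohen \cite{GC}. The usual justification is that these systems have many degrees of freedom. This raises the question studied here: \emph{Can interaction between many units produce linear response, when each unit violates it?}

Smooth dependence on parameters is known for lattices of smooth hyperbolic maps \cite{JL,BFG}, where it already holds at a single site. For lattices of piecewise expanding maps, Keller and K\"unzle \cite{KK} and Keller and Liverani \cite{KL} established existence, uniqueness, and mixing of the SRB measure. Wormell and Gottwald \cite{WG1,WG2} studied the question above for mean-field models, by stochastic reductions and numerically; they found in particular that a smooth distribution of the parameters of the units restores the response. Ruelle \cite{Ru18} argued that singularities of the SRB measure should be harmless when they equidistribute. Wormell \cite{W1,W2} called this property \emph{conditional mixing}, and reduced the convergence of the response formula for Lozi maps to it. Linear response has also been obtained for maps with a cusp \cite{BG} and for certain discontinuous perturbations \cite{Ca}. We know of no earlier proof of linear response for a locally coupled lattice of identical deterministic units which individually violate it.

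\subsection{Informal description of the results}

We consider Kaneko's \cite{Ka} coupled map lattice
\begin{equation}\label{cml}
(T_{t,\ve}\,x)_i=(1-\ve)f_t(x_i)+\frac{\ve}{2d}\sum_{|j-i|=1}f_t(x_j)\,,\qquad i\in\bZ^d\,,
\end{equation}
where $(f_t)$ is a family of piecewise expanding unimodal maps. Our main result (Theorem~\ref{main}) answers the question positively, in every dimension $d\ge1$: \emph{For all small $t$ and all small $\ve>0$, the response is $C^1$ and its derivative is $\Psi_\phi(1)$.} No parameter is excluded, and no horizontality, noise, or heterogeneity is assumed. The coefficients of \eqref{susc} decay exponentially if $d\ge2$, and at least like $e^{-c\sqrt n}$ if $d=1$. Thus the response formula of \cite{ABLP} survives at the endpoint $\eta=1$ as soon as the maps interact. The logarithm in Keller's bound disappears as well, since the marginal densities are Lipschitz functions of the parameters in $L^1$.

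\medskip

Here is the mechanism. The derivative of the SRB measure is singular along the forward images of the hyperplanes $\{x_j=0\}$, where $0$ is the turning point. If $\ve=0$, these images are the hyperplanes $\{x_j=f^k(0)\}$, and a measure carried by one of them never mixes. If $\ve>0$, the first image is a hyperplane
\[
\sum\nolimits_k b_{jk}x_k=f(0)\,,
\]
where $b$ is the inverse of the coupling matrix, and \emph{all} the $b_{jk}$ are nonzero. The next application of $f$ erases the signs of all the $x_k$. The dynamics is infinite-to-one, and it smears the hyperplane much as a random series smears a point.

To turn this into a proof, we first show that the conormal of the image of the hyperplane cannot be predicted from the position (Proposition~\ref{unpred}). By Bessel's inequality, a bounded observable can resonate with only a few directions near a given point, so it does not see the fine position of the hyperplane (Proposition~\ref{smooth}). This step is in the tradition of $L^2$ projection theorems \cite{PS} and of Tsujii's transversality method \cite{Ts}. Conditional mixing (Proposition~\ref{cond}) then follows from ordinary mixing. The idea of deducing a response formula from conditional mixing comes from \cite{Ru18,W2}.

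Section~\ref{S2} contains the precise statements. Section~\ref{S3} collects bounds on transfer operators and on traces of densities on hyperplanes. In Section~\ref{S4} we deduce Theorem~\ref{main} from Proposition~\ref{unpred}, which is proved in Section~\ref{S5}. Appendix~\ref{App} adapts the Lasota--Yorke and mixing estimates of \cite{KK,KL} to our setting. The letters $C$ and $c$ stand for large and small positive constants, whose values may change between occurrences.

\section{Definitions and precise statements}\label{S2}

\subsection{The susceptibility function of a coupled map lattice}

Let $I$ be a compact interval containing $0$ in its interior, and set $I_\pm=\{x\in I\mid\pm x\ge0\}$.

\begin{defn}[Admissible family]\label{adm}
A family $(f_t)_{|t|\le t_0}$ of continuous maps from $I$ to its interior is admissible if:
\begin{enumerate}[(i)]
\item $(t,x)\mapsto f_t(x)$ is $C^3$ on each of $[-t_0,t_0]\times I_\pm$, with $f_0'>1$ on $I_-$ and $f_0'<-1$ on $I_+$;
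\item $f_0^2(0)<0<f_0(0)$, and $f_0$ is topologically mixing on $[f_0^2(0),f_0(0)]$;
\item if $0$ is periodic for $f_0$, with minimal period $P$, then\footnote{This is a slightly stronger form of the goodness condition of \cite{BS,ABLP}.} $(\min|f_0'|)^P>2$.
\end{enumerate}
\end{defn}

We use two classical facts on $f_0$. Its transfer operator acting on $BV(I)$ has a simple eigenvalue at $1$, and the rest of the spectrum lies in a smaller disc \cite[Chapter~3]{B00}. Its invariant density is supported in $[f_0^2(0),f_0(0)]$, where it is bounded above and away from zero \cite{Ko}.

Write $a=(t,\ve)$. The map \eqref{cml} on $I^{\bZ^d}$ is $T=T_a=A\circ F$, where $(Fx)_i=f_t(x_i)$ and $A$ is the linear coupling. A function is \emph{local} if it only depends on the coordinates in a finite set $V$. For small $a$ with $\ve\ge0$, there is a unique probability measure $\mu_a$ such that
\[
\lim_{m\to\infty}\int\phi\circ T_a^m\,\D(h\,\D x)^{\otimes\bZ^d}=\int\phi\,\D\mu_a=:\RR_\phi(a)
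\]
for every bounded local $\phi$ and every probability density $h\in BV(I)$; see \cite{KL} and \S\ref{mixsec}. This is the SRB measure. It is invariant, and its finite-dimensional marginals are absolutely continuous.

A dot denotes either one of $\partial_t$ and $\partial_\ve$. For a local $C^1$ function $\phi$, we set
\[
\Psi_n(a)=\int D(\phi\circ T_a^n)(T_ax)\cdot\dot T_a(x)\,\D\mu_a(x)\,,\qquad
\Psi_\phi(a,z)=\sum_{n=0}^\infty\Psi_n(a)z^n\,.
\]
The integrand is local, bounded, and defined almost everywhere. Finally, put
\[
\gamma=1\ \text{ if } d\ge2\,,\qquad\gamma=1/2\ \text{ if } d=1\,.
\]

\begin{theorem}[Linear response for coupled lattices]\label{main}
Let $(f_t)$ be admissible and let $d\ge1$. There exists $\ve_0>0$ such that the following holds on $U=(-\ve_0,\ve_0)\times(0,\ve_0)$.
\begin{enumerate}[\itshape(a)]
\item For each compact subset of $U$ there are $C,c>0$ such that, on this subset,
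\[
|\Psi_n(a)|\le C|V|^2\sup|\phi|\,e^{-cn^\gamma}\,,\qquad\forall n\ge0\,,
\]
for every finite $V$ and every $C^1$ function $\phi$ of the coordinates in $V$. In particular, $\Psi_\phi(a,z)$ converges absolutely for $|z|\le1$, and it is holomorphic in a disc of radius larger than one if $d\ge2$.

\item If $\phi$ is local and continuous, then $\RR_\phi$ is $C^1$ on $U$. If $\phi$ is $C^1$, then
\[
\dot\RR_\phi(a)=\Psi_\phi(a,1)\,,\qquad\forall a\in U\,.
\]
If $\phi$ is $C^2$ and $d\ge2$, then $\dot\RR_\phi$ is locally H\"older.

\item For each finite $V$, the density of the marginal of $\mu_a$ on $I^V$ is a locally Lipschitz function of $a\in U$ with values in $L^1(I^V)$.
\end{enumerate}
\end{theorem}

Since $\RR_\phi(t,\ve)\to\RR_\phi(t,0)$, the result of \cite{dLS} shows that the constants must in general degenerate as $\ve\to0$. We do not know whether $\RR_\phi$ has higher derivatives, nor whether one can take $\gamma=1$ for $d=1$.

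\begin{remark}[Fractional derivatives and finite lattices]
Fix $\ve\in(0,\ve_0)$ and freeze $t$ outside of a small interval, as in \cite{ABLP}. By \emph{(b)} and \cite[Lemma~2.2]{ABLP}, the Marchaud derivative of order $\eta$ of $t\mapsto\RR_\phi(t,\ve)$ tends to $\Psi_\phi(a,1)$ as $\eta\uparrow1$, for any perturbation.

By \S\ref{mixsec}, the response $\RR^N_\phi$ of the periodic lattice $(\bZ/N\bZ)^d$ differs from $\RR_\phi$ by $O(e^{-cN})$. Hence
\[
\RR^N_\phi(t+s,\ve)-\RR^N_\phi(t,\ve)=s\,\Psi_\phi(a,1)+o(s)+O(e^{-cN})\,,
\]
with $o(s)$ independent of $N$. A finite lattice thus responds linearly down to perturbations which are exponentially small in $N$. We do not claim that $\RR_\phi^N$ is differentiable.
\end{remark}

\subsection{The lattice of tent maps}

Let $f_s(x)=1-s|x|$, with $\sqrt2<s<2$. For small $\delta>0$, the interval $[1-s-3\delta,1+\delta]$ is mapped into its interior by $f_s$ and by the maps with nearby slopes. The map $f_s$ is topologically mixing on $[1-s,1]$, and condition (iii) holds since $P\ge2$. So the tent family is admissible near each such $s$, and compactness gives:

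\begin{corollary}[Coupled tent maps]
For each $d\ge1$ and each compact interval $J\subset(\sqrt2,2)$, there is $\ve_0>0$ such that the conclusions of Theorem~\ref{main} hold for the lattice of tent maps, for all $(s,\ve)\in J\times(0,\ve_0)$.
\end{corollary}

\section{Transfer operators and traces}\label{S3}

\subsection{Basic formulas}\label{basic}

We work on the torus $\Lambda=(\bZ/N\bZ)^d$, with $N$ even and large, and with graph distance $|i-j|$. Constants never depend on $N$. The coordinate $(T^nx)_i$ only depends on the $x_j$ with $|j-i|\le n$. So an integral involving a local function, finitely many iterates, and a product measure has the same value on $\Lambda$ and on $\bZ^d$ if $N$ is large. The number $\ve_0$ will be reduced finitely many times.

Write $f=f_t$ and $c_1=f(0)$. Fix $1<\lambda<\lambda_1<\min|f_0'|$, with $\lambda^P>2$ in the periodic case. We may assume $|f'|\ge\lambda_1$. Extend $f|_{I_\pm}$ affinely to $C^1$ diffeomorphisms $f_\pm$ of $\bR$, and set $f=f_\pm$ on $\{\pm x\ge0\}$. Put $g=1/f'$, with $g(0)=0$, and let $\bg(x)$ be the diagonal matrix with entries $g(x_i)$.

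Let $b=A^{-1}$, which is symmetric, and let $p^k_{ij}$ be the entries of the $k$th power of the matrix $(\lambda_1^{-1}|b_{ij}|)$. For small $\ve_0$, the Neumann series gives
\begin{equation}\label{pk}
\sum\nolimits_j p^k_{ij}\,e^{2|i-j|}\le\lambda^{-k}\,.
\end{equation}
Expanding $b$ in powers of the adjacency matrix of the bipartite graph $\Lambda$, we see that all contributions to a given entry have the same sign. Therefore
\begin{equation}\label{blow}
(-1)^{|k|}\,b_{k0}\ge(\ve/2d)^{|k|}\,,\qquad\forall k\in\Lambda\,.
\end{equation}

If the partial derivatives of an integrable function $\rho$ are finite measures, we let $\|\rho\|$ be the largest of the total masses of the $|\partial_i\rho|$. Then
\begin{equation}\label{supb}
\int\operatorname*{ess\,sup}_{x_i}|\rho|\,\prod_{k\ne i}\D x_k\le\|\rho\|/2\,.
\end{equation}
Let $BV$ be the space of such functions supported in $I^\Lambda$. On $BV$ we have $\|\rho\|_1\le C\|\rho\|$. Let $\rho_j^\pm$ be the limit of $\rho$ as $x_j\to0^\pm$, and let $\rho^\pm_{j,r}$ be its average over $0<\pm x_j<r$. These are functions of the other coordinates, and
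\begin{equation}\label{trace}
\sum_\pm\|\rho_j^\pm-\rho^\pm_{j,r}\|_1\le|\partial_j\rho|\{|x_j|\le r\}\,,\qquad
\|\rho^\pm_{j,r}\|\le\frac1r\max_i|\partial_i\rho|\{|x_j|\le r\}\,.
\end{equation}
Define two measures on the hyperplane $\{x_j=0\}$ by
\[
\nu_j(\rho)=\delta_0\otimes\sum_\pm|g(0^\pm)|\,\rho_j^\pm\,,\qquad\bar\nu_j(\rho)=\delta_0\otimes\sum_\pm|\rho^\pm_j|\,.
\]
The Leibniz formula reads
\begin{equation}\label{leib}
\partial_j\bigl(g(x_j)\rho\bigr)=g(x_j)\,\partial_j\rho+g'(x_j)\rho-\nu_j(\rho)\,.
\end{equation}
Testing against smooth functions gives $\partial_jF_*\rho=F_*\partial_j(g(x_j)\rho)$ and $\partial_iA_*\rho=\sum_jb_{ij}A_*\partial_j\rho$. In particular, $F_*$, $A_*$, and the transfer operator $\LL=T_*$ are bounded on $BV$. For $\rho_m=\LL^m\rho_0$ and $m\ge1$, iteration yields
\begin{equation}\label{grad}
\partial_i\rho_m=\sum_{k=1}^m\sum_jT^k_*\Bigl(W^k_{ij}\bigl[g'(x_j)\rho_{m-k}-\nu_j(\rho_{m-k})\bigr]\Bigr)+\sum_jT^m_*\bigl(W^m_{ij}\,g(x_j)\,\partial_j\rho_0\bigr)\,,
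\end{equation}
where $W^k(x)=b\,\bg(T^{k-1}x)\,b\cdots\bg(Tx)\,b$. Hence, for any Borel set $E$,
\begin{equation}\label{gradE}
|\partial_i\rho_m|(E)\le C\int_E\LL^m|\rho_0|+\sum_{k=1}^m\sum_jp^k_{ij}\,\bar\nu_j(\rho_{m-k})(T^{-k}E)+\sum_jp^m_{ij}\,|\partial_j\rho_0|(T^{-m}E)\,.
\end{equation}

Say that $j$ \emph{returns to $i$ at time $k$} if $T^k(I^\Lambda\cap\{x_j=0\})$ meets $\{|x_i|\le r_0\}$. If $r_0$ and $\ve_0$ are small, there are numbers $\pi_k\le\lambda^{-k}$ such that
\begin{equation}\label{ret}
\sum_{j\text{ returns to }i\text{ at time }k}p^k_{ij}\le\pi_k\quad\forall i,k\,,\qquad\text{and}\qquad\sum_{k\ge1}\pi_k<1\,.
\end{equation}
Indeed, take $\pi_k=\lambda^{-k}$ if $k>k_0$ or (in the periodic case) if $P$ divides $k$. Since $\lambda^P>2$, these numbers have sum less than one for large $k_0$. For the finitely many remaining $k$, the site $i$ does not return to itself, because $(T^kx)_i$ is close to $f_0^k(x_i)$, while $\sum_{j\ne i}p^k_{ij}=O(\ve_0)$.

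\subsection{Uniform mixing}\label{mixsec}

The next lemma is essentially due to \cite{KK,KL}. A proof in our setting is given in Appendix~\ref{App}.

\begin{lemma}[Uniform Lasota--Yorke bound and mixing]\label{mix}
If $\ve_0$ is small, there are $C$ and $\theta<1$ such that for all $a\in\overline U$, $n\ge0$, and $\rho\in BV$,
\begin{equation}\label{LY}
\|\LL^n\rho\|\le C\theta^n\|\rho\|+C\|\rho\|_1\,.
\end{equation}
If $\int\rho=0$ and $G$ is a bounded function of the coordinates in $V$, then
\begin{equation}\label{dec}
\Bigl|\int(G\circ T^n)\,\rho\,\D x\Bigr|\le C|V|\,\theta^n\sup|G|\,\|\rho\|\,.
\end{equation}
\end{lemma}

From now on we fix a smooth probability density $h$, supported in the interior of $I$ and positive on $[f_0^2(0),f_0(0)]$, and we set
\[
\rho_m=\LL^m(h^{\otimes\Lambda})\,,\qquad\mu^m=\rho_m\,\D x\,.
\]
Lemma~\ref{mix} has the following consequences, with constants uniform on $\overline U$.
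\begin{enumerate}[(M1)]
\item We have $\|\rho_m\|\le C$. By \eqref{supb}, the one-site marginals of $\mu^m$ have uniformly bounded densities.
\item The marginals on $V$ of $\mu^m$ and of $\mu^{\min(m,\ell)}$ differ by at most $C|V|\theta^\ell$ in total variation. Under the latter measure, blocks of coordinates at mutual distances larger than $2\ell$ are independent.
\item For fixed $V$, the marginal of $\mu^m$ on $V$ converges in total variation, as $a\to0$, to its value at $a=0$, uniformly in $m$.
\end{enumerate}
For (M3), note that (M2) reduces the claim to a fixed $m$. Weak convergence is then clear, and the marginals lie in a compact subset of $L^1$ by (M1).

By (M2), the measures $\mu^m$ converge as $m\to\infty$, both on $\Lambda$ and on $\bZ^d$. On $\bZ^d$ the limit is $\mu_a$, and \eqref{dec} shows that any other density in $BV(I)$ gives the same limit. The marginals of the two limits on a fixed $V$ differ by $O(\theta^{N/4})$.

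\subsection{Light cones and regularity of traces}

We now assume $\ve>0$ and put $K=4d/\ve$. Unless otherwise stated, constants may from now on depend on a positive lower bound for $\ve$.

\begin{lemma}[Light cone]\label{cone}
Let $i,j\in\Lambda$, $v\in\bR$, and $1\le k<N/4$. Let $\sigma$ be an integrable function of $x'\in\bR^{\Lambda\setminus\{j\}}$, and write $(v,x')$ for the configuration with $x_j=v$. Then
\[
\int 1_{\{|(T^k(v,x'))_i|\le r\}}\,|\sigma(x')|\,\D x'\le K^kr\,\|\sigma\|\,,\qquad\forall r>0\,.
\]
The same bound holds with $T^{k-1}A$ in place of $T^k$.
\end{lemma}

\begin{proof}
At least one of the two sites $i\pm(k,0,\dots,0)$ differs from $j$; call it $i'$. There is a single path of length $k$ from $i'$ to $i$. So, as a function of $x_{i'}$ alone, $(T^kx)_i$ is a composition of $k$ maps of the form $u\mapsto\frac\ve{2d}f(u)+\text{const}$. Taking preimages under such a map multiplies Lebesgue measure by at most $K$. We conclude by \eqref{supb}. For $T^{k-1}A$, the first map is $u\mapsto\frac\ve{2d}u+\text{const}$.
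\end{proof}

\begin{lemma}[Thin slabs]\label{slab}
There are $\alpha\in(0,1]$ and $C$ such that for all $r>0$ and $k\ge1$, all $N\ge N(r,k)$, and all $m,i,j$,
\[
|\partial_i\rho_m|\{|x_j|\le r\}\le Cr^\alpha\,,\qquad\bar\nu_j(\rho_m)\{|(T^kx)_i|\le r\}\le C(K^kr)^\alpha\,.
\]
\end{lemma}

\begin{proof}
Let $H_1(r)$ be the supremum of $|\partial_i\rho_m|\{|x_j|\le r\}$ over $m,i,j$, and let $H_0(r)$ be the same supremum restricted to $i=j$. Both are bounded, by (M1). Choose $s\in(0,1)$ such that the numbers $\pi'_k=\pi_k+s\lambda^{-k}$ have sum less than one, and set $H=H_0+sH_1$. Let $k<N/4$. We replace the traces by averages at scale $r'=2K^kr/s$. Then \eqref{trace} and Lemma~\ref{cone} give
\begin{equation}\label{nuH}
\bar\nu_j(\rho_m)\{|(T^kx)_i|\le r\}\le H_0(r')+2K^k\frac r{r'}H_1(r')=H(2K^kr/s)\,.
\end{equation}
Now apply \eqref{gradE} to a slab $\{|x_j|\le r\}$ with $r\le r_0$. The first and last terms are $O(r)$ by \eqref{LY} and \eqref{supb}, since $|\partial_j\rho_0|$ has bounded norm. We estimate the middle term with \eqref{nuH}, using \eqref{ret} for $H_0$ and \eqref{pk} for $H_1$. This gives
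\[
H(r)\le Cr+C\lambda^{-N/4}+\sum_{k\ge1}\pi'_k\,H(2K^kr/s)\,.
\]
For $r>r_0$ this holds trivially. Choose $\alpha$ so small that $\theta':=\sum_k\pi_k'(2K^k/s)^\alpha<1$. The finite number $Y=\sup_rH(r)/(r^\alpha+\lambda^{-N/4})$ then satisfies $Y\le C+\theta'Y$. So $Y\le C$, and the lemma follows, using \eqref{nuH} for the second bound.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{S4}

\subsection{Unpredictability of the conormal, and smoothing}\label{setup}

Fix $m\ge0$ and $\tau\ge1$. Let $\bP$ be the law of the orbit $x(-m),\dots,x(0)$ of $T$, where $x(-m)$ has law $\mu^0$. Given $v\in\bR$, we overwrite $f(x_0(0))$ by $v$ and continue the orbit. That is, we set $y'=(f(x_k(0)))_{k\ne0}$ and
\[
y=(v,y')\,,\qquad x(l)=T^{l-1}Ay\quad(1\le l\le\tau)\,,\qquad Z=Fx(\tau)=Sy\,,
\]
where $S=(FA)^\tau$. We call $(x(l))_{-m\le l\le\tau}$ the \emph{modified orbit}. The choice $v=f(x_0(0))$ gives the \emph{ordinary orbit}. Let $\bP^*$ be the product of $\bP$ with Lebesgue measure on $\{|v-c_1|\le1\}$.

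Along the inverse branch of $S$ which sends $Z$ to $y$, the gradient of $v$ with respect to $Z$ is the \emph{conormal}
\[
\xi=\bg(x(\tau))\,b\cdots\bg(x(1))\,b\,e_0\,,
\]
where $e_0$ is the basis vector at site $0$. By \eqref{pk}, we have $\sum_k|\xi_k|\le1$. For small $r>0$, set $B=\{k\in\Lambda\mid|k|\le|\log r|\}$, and let $|\cdot|_B$ denote the supremum norm over $B$. The following proposition is proved in Section~\ref{S5}.

\begin{proposition}[Unpredictability of the conormal]\label{unpred}
There are $\tau\ge1$ and $C,c>0$ such that for all small $r$, all $N\ge N(r)$, and all $m$, there is a measurable set $\GG$ of modified orbits with the following properties.
\begin{enumerate}[(i)]
\item For each fixed $v$ with $|v-c_1|\le1/2$, we have $\bP(\GG^c)\le Ce^{-c|\log r|^\gamma}$.
\item For each measurable $\zeta\colon\bR^\Lambda\to\bR^B$, we have
\[
\bP^*\bigl(\GG\cap\{|\xi-\zeta(Z)|_B\le r^{1/40}\}\bigr)\le r^{10}\,.
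\]
\end{enumerate}
\end{proposition}

We fix this $\tau$. Let $\varpi$ be a smooth probability density supported in $(-1,1)$, and set
\[
\varpi_r(v)=r^{-1}\varpi((v-c_1)/r)\,,\qquad\chi_r=\varpi_r-\varpi_{r/2}\,.
\]
Thus $\chi_r(v)=r^{-1}\chi((v-c_1)/r)$, where $\chi$ is smooth and $\int\chi=0$.

\begin{proposition}[Smoothing]\label{smooth}
Let $\sigma\ge0$ be a function of $y'$ with $\|\sigma\|\le1$, which is bounded above by the density of $y'$ under $\bP$. Then, for all small $r$ and all $N\ge N(r)$,
\[
\|S_*(\chi_r\otimes\sigma)\|_1\le Ce^{-c|\log r|^\gamma}\,,
\]
uniformly in $m$ and $\sigma$.
\end{proposition}

\begin{proof}
Let $|G|\le1$ be measurable. We must bound $\mathcal I=\int\chi_r(v)G(Sy)\sigma(y')\,\D y$. Set
\[
\delta=r^{3/4}\,,\qquad s_k=r^{1/8}(1+|k|)^{-d-1}\,.
\]

\emph{Step 1: Regularisation.} Let $\tilde\sigma$ be the convolution of $\sigma$ with the product of the densities $(2s_k)^{-1}e^{-|y_k|/s_k}$, $k\ne0$. Then $\|\tilde\sigma\|\le1$, $\int\tilde\sigma\le1$, and
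\begin{equation}\label{loglip}
\|\tilde\sigma-\sigma\|_1\le Cr^{1/8}\,,\qquad\tilde\sigma(y'+w)\le\tilde\sigma(y')\exp\sum\nolimits_k|w_k|/s_k\,.
\end{equation}
For $i=1,2$, let $Y_i$ be the set of $y\in\bR^\Lambda$ such that $|x_k(l)|>is_k$ for all $k$ and all $1\le l\le\tau$. By Lemma~\ref{cone}, for each $v$ the set of $y'$ with $(v,y')\notin Y_2$ has $\tilde\sigma$-measure $O(r^{1/8})$.

\emph{Step 2: Averaging over translations of $Z$.} For $u\in[-\delta,\delta]^B$ and $y\in Y_1$, let $\Theta_uy$ be the point obtained from $Sy+u$ by applying $b$ and those inverse branches $f_\pm^{-1}$ which lead from $Sy$ to $y$. By \eqref{pk}, the coordinates $y_k$ and $x_k(l)$ move by at most $\delta_k=\delta e^{-2\operatorname{dist}(k,B)}$. For small $r$ we have $\sum_k\delta_k/s_k\le r^{1/2}$. Therefore no $x_k(l)$ changes sign, $S\Theta_uy=Sy+u$, the map $\Theta_u$ is injective, and $\Theta_uY_1\supset Y_2$. Moreover, the Jacobian of $\Theta_u$ is $1+O(r^{1/2})$, and by \eqref{loglip} the map $\Theta_u$ changes $\tilde\sigma$ by a factor $1+O(r^{1/2})$. Since $\int|\chi_r|\le2$, a change of variables gives
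\[
\mathcal I=\int_{Y_1}\chi_r\bigl((\Theta_uy)_0\bigr)\,G(Sy+u)\,\tilde\sigma(y')\,\D y+O(r^{1/8})\,.
\]
The inverse branches have Lipschitz derivatives for the supremum norm, so that $(\Theta_uy)_0=v+\xi\cdot u+O(\delta^2)$. Only the range $|v-c_1|\le2\delta$ contributes. Hence dropping the term $O(\delta^2)$ costs $O(r^{-2}\delta^3)=O(r^{1/4})$.

Now let the $u_k$, $k\in B$, be independent with density $\delta^{-1}\varpi(\cdot/\delta)$, and put
\[
\Phi(y)=\bE_u\bigl[\chi_r(v+\xi\cdot u)\,G(Z+u)\bigr]\,.
\]
We have $\xi\cdot DS\,e_0=1$, where $DS\,e_0$ is bounded and supported within distance $\tau$ of $0$. So $|\xi|_B\ge c$, the density of $\xi\cdot u$ is at most $C/\delta$, and
\begin{equation}\label{Phi}
|\Phi|\le C\delta^{-1}1_{\{|v-c_1|\le2\delta\}}\,.
\end{equation}
We can thus return from $\tilde\sigma$ to $\sigma$, and then use the upper bound on $\sigma$ and Proposition~\ref{unpred}(i). We get
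\begin{equation}\label{IPhi}
|\mathcal I|\le\int_\GG|\Phi|\,\D\bP^*+Cr^{1/8}+Ce^{-c|\log r|^\gamma}\,.
\end{equation}

\emph{Step 3: Resonant directions.} For $\zeta\in\bR^B$, set $\hat G_Z(\zeta)=\bE_u[G(Z+u)e^{i\zeta\cdot u}]$, and let $\Omega(Z)$ be the open set where $|\hat G_Z|>r^2$. Fourier inversion gives
\[
|\Phi|\le\int_\bR|\hat\chi(rs)|\,|\hat G_Z(s\xi|_B)|\,\D s\,,\qquad|\hat\chi(s)|\le C\min(|s|,s^{-2})\,.
\]
Call $y$ \emph{resonant} if $s\xi|_B\in\Omega(Z)$ for some $s$ with $r^{-5/6}\le|s|\le r^{-2}$. If $y$ is not resonant, then $|\Phi|\le Cr\cdot r^{-5/3}+C$. So these points contribute $O(\delta r^{-2/3})=O(r^{1/12})$ to \eqref{IPhi}.

Let $\zeta_1,\dots,\zeta_n\in\Omega(Z)$ be at mutual distances at least $r^{-4/5}$ for $|\cdot|_B$. Since $\hat\varpi$ decays rapidly and $\delta r^{-4/5}=r^{-1/20}$, we have $|\bE_ue^{i(\zeta_j-\zeta_{j'})\cdot u}|\le r^4/2$ for $j\ne j'$ and small $r$. For suitable unimodular numbers $\omega_j$, the Cauchy--Schwarz inequality gives
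\[
nr^2\le\bE_u\Bigl[G(Z+u)\sum_j\omega_je^{i\zeta_j\cdot u}\Bigr]\le\bigl(n+n^2r^4/2\bigr)^{1/2}\,,
\]
so that $n\le2r^{-4}$. Choosing points greedily along an enumeration of the rational vectors, we obtain at most $2r^{-4}$ measurable functions $\zeta_j(Z)$ such that each point of $\Omega(Z)$ is within $r^{-4/5}$ of one of them.

If $y$ is resonant, then $|\xi-\zeta_j(Z)/s|_B\le r^{1/30}$ for some $j$. Rounding $s$ to an integer, we see that $\xi$ is within $r^{1/40}$ of one of $O(r^{-6})$ measurable functions of $Z$. By Proposition~\ref{unpred}(ii) and \eqref{Phi}, the resonant points contribute $O(r^4/\delta)$ to \eqref{IPhi}. This ends the proof.
\end{proof}

\subsection{Conditional mixing}

Let $\phi$ be a $C^1$ function of the coordinates in $V$, with $\sup|\phi|\le1$. Set $\bar\phi=\phi-\lim_m\mu^m(\phi)$, the limit being taken on $\Lambda$. By \eqref{dec} and (M2),
\begin{equation}\label{dec2}
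\Bigl|\int(\bar\phi\circ T^n)\,\rho\,\D x\Bigr|\le C|V|\theta^n\|\rho\|\,,\qquad\forall\rho\in BV\,.
\end{equation}
For $w\colon I^\Lambda\to\bR$, put $\|w\|_{\Lip}=\sup|w|+\Lip(w)$, using the supremum metric on $I^\Lambda$.

\begin{proposition}[Conditional mixing]\label{cond}
For all $n\ge0$, all $N\ge N(n,\phi)$, and all $m$, $j$, and $w$,
\[
\Bigl|\int w\cdot(\bar\phi\circ T^n)\,\D\nu_j(\rho_m)\Bigr|\le C|V|\,\|w\|_{\Lip}\,e^{-cn^\gamma}\,.
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large, $j=0$, $w\ge0$, and $\|w\|_{\Lip}\le1$. By \eqref{trace} and Lemma~\ref{slab}, replacing the two traces of $\rho_m$ by their averages at a scale $s$ costs $O(s^\alpha)$. Fix one of the two averages, multiply it by $s\,w(0,\cdot)$, and push the result forward by $f$ in each coordinate. After division by a constant, we obtain a function $\sigma$ satisfying the assumptions of Proposition~\ref{smooth}. It remains to bound $s^{-1}|\Gamma(c_1)|$, where
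\[
\Gamma(v)=\int\bar\phi\bigl(T^{n-1}A(v,y')\bigr)\,\sigma(y')\,\D y'\,.
\]
Let $r_i=2^{-i}\theta^{n/2}$ for $i\ge1$. Since $\|A_*(\varpi_r\otimes\sigma)\|\le C/r$, the bound \eqref{dec2} gives $|\int\varpi_{r_1}\Gamma|\le C|V|\theta^{n/2}$. Since $T^{n-1}A=T^{n-1-\tau}AS$, Proposition~\ref{smooth} gives
\[
\Bigl|\int(\varpi_{r_i}-\varpi_{r_{i+1}})\,\Gamma\Bigr|\le Ce^{-c(n+i)^\gamma}\,.
\]
Finally, $\Lip(\Gamma)\le C^n\Lip(\phi)$, so $|\Gamma(c_1)-\int\varpi_{r_i}\Gamma|\le e^{-n}$ for some $i=i(n,\phi)$. Only finitely many scales are involved, so all these bounds hold for $N\ge N(n,\phi)$. Summing them, we get $|\Gamma(c_1)|\le C|V|e^{-cn^\gamma}$. We conclude by taking $s=e^{-cn^\gamma/2}$.
\end{proof}

\begin{corollary}[Mixing of derivatives]\label{dermix}
For all $n\ge0$, all $N\ge N(n,\phi)$, and all $m$, $i$, and $w$,
\[
\Bigl|\int w\,g(x_i)\,(\bar\phi\circ T^n)\,\D(\partial_i\rho_m)\Bigr|\le C|V|\,\|w\|_{\Lip}\,e^{-cn^\gamma}\,.
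\]
\end{corollary}

\begin{proof}
Assume $\|w\|_{\Lip}\le1$. For $m=0$, use \eqref{dec2}. For $m\ge1$, insert \eqref{grad}. Let $c'>0$ be small. The terms involving $T^k_*$ with $k>c'n^\gamma$ have total mass $O(\lambda^{-c'n^\gamma})$. For each smaller $k$, we get a linear combination, whose coefficients have absolute sum at most $C^k$, of integrals
\[
\int(w\circ T^k)\,\prod_{l=1}^kg\bigl((T^lx)_{j_l}\bigr)\,(\bar\phi\circ T^{n+k})\,\D\varsigma\,.
\]
Here $\varsigma$ is either some $\nu_j(\rho_{m-k})$, or one of the densities $g'(x_j)\rho_{m-k}$ and $g(x_j)\partial_j\rho_0$, which have bounded norm. In both cases, $\varsigma$ satisfies the bound of Proposition~\ref{cond}, and $|\varsigma|$ satisfies the second bound of Lemma~\ref{slab}. (For densities, use \eqref{dec2}, \eqref{LY}, and \eqref{supb}.)

Replace $g$ by a function bounded by $1$, with Lipschitz constant $C/s$, which agrees with $g$ outside $[-s,s]$. This costs at most $C^ks^\alpha$, and the weight in front of $\bar\phi\circ T^{n+k}$ now has Lipschitz norm at most $C^k/s$. The contribution of $k$ is therefore at most $C^k(s^\alpha+s^{-1}|V|e^{-cn^\gamma})$. Take $s=e^{-cn^\gamma/2}$, and then $c'$ small enough.
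\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}

Let $\phi$ be as above, and define $\Psi_{n,m}(a)$ like $\Psi_n(a)$, with $\mu^m$ in place of $\mu_a$. We may compute it on an arbitrarily large torus. Put $w=b\,\dot T$. The functions $w_i$ have bounded Lipschitz norm, and $\partial_iw_i$ is a piecewise $C^1$ function of $x_i$ alone. (If the dot is $\partial_t$, then $w_i=\partial_tf_t(x_i)$. If it is $\partial_\ve$, then $w=b\,\dot A\,Fx$.) Since $DT^{-1}\dot T=\bg\,w$, we have
\[
\Psi_{n,m}=\sum_i\int\partial_i(\bar\phi\circ T^{n+1})\,w_i\,g(x_i)\,\rho_m\,\D x=-\sum_i\int\bar\phi\circ T^{n+1}\,\D\bigl[\partial_i\bigl(w_i\,g(x_i)\rho_m\bigr)\bigr]\,,
\]
where $i$ runs over the sites within distance $n+1$ of $V$. By \eqref{leib}, the measure in brackets is the sum of $w_ig(x_i)\partial_i\rho_m$, of $-w_i\nu_i(\rho_m)$, and of a density with bounded norm. Corollary~\ref{dermix}, Proposition~\ref{cond}, and \eqref{dec2} give
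\begin{equation}\label{unif}
|\Psi_{n,m}(a)|\le C|V|^2e^{-cn^\gamma}\,,\qquad\forall n,m\ge0\,,
\end{equation}
locally uniformly in $a\in U$. On the other hand, (M2) implies
\begin{equation}\label{conv}
|\Psi_{n,m}(a)-\Psi_n(a)|\le C_\phi\,C^n\theta^m\,.
\end{equation}
Letting $m\to\infty$ in \eqref{unif} proves claim (a).

Next, set $\RR_M(a)=\int\phi\circ T_a^M\,\D\mu^0$, on $\bZ^d$. The integrand is uniformly Lipschitz in $a$. For any given parameter and almost every $x$, the finitely many coordinates of the orbit which matter are nonzero, so the integrand is $C^1$ near this parameter. By dominated convergence, $\RR_M$ is $C^1$, with
\[
\dot\RR_M=\sum_{n=0}^{M-1}\Psi_{n,M-1-n}\,.
\]
By \eqref{unif} and \eqref{conv}, this converges to $\Psi_\phi(a,1)$ locally uniformly on $U$, while $\RR_M\to\RR_\phi$. So $\RR_\phi$ is $C^1$ and $\dot\RR_\phi=\Psi_\phi(\cdot,1)$.

By (a), we have $|\dot\RR_\phi|\le C|V|^2\sup|\phi|$ locally on $U$. Uniform approximation then shows that $\RR_\phi$ is $C^1$ for continuous $\phi$, and duality gives claim (c).

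Finally, let $d\ge2$ and $\phi\in C^2$. Then \eqref{unif} and \eqref{conv} give $|\dot\RR_M-\dot\RR_\phi|\le Ce^{-cM}$. By (M1), the relevant coordinates of the orbits under $T_a$ and $T_{a'}$ have the same signs outside a set of measure $C^M|a-a'|$. Hence $|\dot\RR_M(a)-\dot\RR_M(a')|\le C^M|a-a'|$. Taking for $M$ a small multiple of $|\log|a-a'||$, we find that $\dot\RR_\phi$ is locally H\"older. \qed

\section{Proof of Proposition~\ref{unpred} on the conormal}\label{S5}

We shall exhibit many space-time points at which the sign of $x_k(l)$ can be changed without changing $Z$, and show that these signs can be read off from $\xi$.

\subsection{Free points}

Define the \emph{margins} of a modified or ordinary orbit by
\[
\mg_k(l)=|x_k(l)|\quad(l>-m)\,,\qquad\mg_k(-m)=\min\bigl(|x_k(-m)|,\,h(x_k(-m))\bigr)\,.
\]
Set $e(k,l)=\lambda^{-l/2}e^{-|k|}$, so that $p^l_{jk}\le e(j-k,l)^2$ by \eqref{pk}. Put
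\[
\Sigma=\sum_{k\in\bZ^d,\ l\ge1}e(k,l)\,,\qquad C_1=1+\sup_{t,x}|f_t'(x)|\,,\qquad C_2=2C_1\Sigma\,(1+\Lip(h))\,.
\]
Let $r_*>0$ be a small constant, to be fixed in Lemma~\ref{pos}.

\begin{defn}[Free point]
A point $(k,l)$, with $l\ge1$, is free if $|x_k(l)|<r_*$ and
\begin{equation}\label{free}
\mg_j(l')>C_2\,r_*\,e(j-k,l-l')\,,\qquad\forall j\in\Lambda\,,\ \forall\,{-m}\le l'<l\,.
\end{equation}
It is $\ell$-free if $|x_k(l)|<r_*$ and \eqref{free} holds whenever $|j-k|\le\ell$ and $l-l'\le\ell$.
\end{defn}

Put $v_0=f(x_0(0))$. A modified orbit is determined by $(Z,v_0)$ and by its \emph{itinerary} $\omega_k(l)=\sign x_k(l)$, $-m\le l\le\tau$. By the change of variables formula, the conditional law of $\bP^*$ given $(Z,v_0)$ assigns to each modified orbit a probability proportional to
\begin{equation}\label{weight}
1_{\{|v-c_1|\le1\}}\,\prod_kh(x_k(-m))\,\prod_{k,l}|g(x_k(l))|\,.
\end{equation}
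We ignore the null set where some $x_k(l)$ vanishes.

\begin{lemma}[Flipping free points]\label{flip}
If $r_*$ is small, there is $\beta>0$ with the following property. Suppose that a modified orbit with $|v-c_1|\le1/2$ has $n$ free points in a set $\mathcal Q\subset\Lambda\times[1,\tau]$. Then its conditional probability, given $(Z,v_0)$ and the itinerary outside $\mathcal Q$, is at most $(1+\beta)^{-n}$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be any set of free points in $\mathcal Q$. Reverse the itinerary on $\mathcal S$, and apply the corresponding inverse branches to $(Z,v_0)$. This produces a sequence $\tilde x(l)$, whose coordinates are the images under $f_\pm^{-1}$ of those of $\tilde y(l)$. Here $\tilde y(\tau)=Z$ and $\tilde y(l)=b\tilde x(l+1)$, except that $\tilde y_0(0)=v_0$. Writing $y(l)=Fx(l)$, we have
\[
|\tilde x_k(l)-x_k(l)|\le\lambda_1^{-1}|\tilde y_k(l)-y_k(l)|+C_1r_*1_{\mathcal S}(k,l)\,.
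\]
Backward induction and \eqref{free} give, with sums over the $(k,l)\in\mathcal S$ such that $l>l'$,
\begin{equation}\label{move}
\frac{|\tilde y_j(l')-y_j(l')|}{\lambda_1}\le C_1r_*\sum p^{l-l'}_{jk}\le\frac{C_1}{C_2}\,\mg_j(l')\sum e(j-k,l-l')\le\frac{\mg_j(l')}{2(1+\Lip(h))}\,.
\end{equation}
Since $c_1-y_j(l')\ge\lambda_1\mg_j(l')$, we get $\tilde y_j(l')<c_1$. So $\tilde x$ is a true modified orbit, with the prescribed itinerary. Its parameter $\tilde v=(b\tilde x(1))_0$ satisfies $|\tilde v-v|\le Cr_*\le1/2$.

We now compare the weights \eqref{weight}. By \eqref{move}, each factor $h(x_j(-m))$ is multiplied by at least $1-\epsilon_j$, where $\epsilon_j\le1/2$ and $\sum_j\epsilon_j\le|\mathcal S|/2$. Each factor $|g|$ at a point of $\mathcal S$ is multiplied by at least $1/C$. The product of the other factors is multiplied by at least $e^{-C|\mathcal S|}$, because $\log|g|$ is Lipschitz on each side of $0$ and the total displacement is $O(|\mathcal S|)$. So the weight of $\tilde x$ is at least $\beta^{|\mathcal S|}$ times that of $x$, for some $\beta>0$. Summing over all $\mathcal S$ gives the factor $(1+\beta)^n$.
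\end{proof}

For the ordinary orbit, (M1) gives $\bP(\mg_j(l)\le s)\le Cs$, with $C$ uniform on $\overline U$. Hence
\begin{equation}\label{tail}
\bP\bigl((k,l)\text{ is $\ell$-free but not free}\bigr)\le Cr_*e^{-c\ell}\,.
\end{equation}
By Lemma~\ref{cone}, applied to the density of $y'$, the same bounds hold for the modified orbit with any fixed $v$, with $C$ depending on $\tau$ and $\ve$. The two orbits coincide at the sites $|j|>\tau$. So, if $|k|>\ell+\tau$, the point $(k,l)$ is $\ell$-free for one of them if and only if it is for the other. For the ordinary orbit, this event only depends on the coordinates of $x(\max(-m,l-\ell))$ within distance $2\ell$ of $k$.

\begin{lemma}[Free points have positive density]\label{pos}
One can choose $r_*$, $\ve_0$, and $p_0>0$ such that, for the ordinary orbit, each point $(k,l)$ with $l\ge1$ is free with probability at least $p_0$, for all $m$ and all $a\in\overline U$.
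\end{lemma}

\begin{proof}
First let $a=0$. Choose $x_*\in(f^2(0),f(0))$, outside of $\{f^i(0)\mid i\ge1\}$, whose orbit hits $0$, for the first time at time $q\ge0$. (If $0$ is not periodic, take $x_*=0$. Otherwise its orbit is finite, while its preimages are dense.) Consider the stationary process of $f$ at the site $k$. With probability at least $cr_*$, the point $x_k(l-q)$ is within $r_*/(2C_1^q)$ of $x_*$. On this event, $|x_k(l)|<r_*$. Moreover, if $r_*$ is small in terms of $\ell$, the points $x_k(l-1),\dots,x_k(l-\ell)$ stay at a distance from $0$ which is bounded below in terms of $\ell$ only.

The density $h$ dominates a multiple of the invariant density, and it is bounded below on the support of the latter. The other sites are independent of the site $k$, and they satisfy \eqref{free} with probability $1-O(r_*)$. So there is $c_*>0$, independent of $\ell$ and $m$, such that $(k,l)$ is $\ell$-free with probability at least $c_*r_*$ whenever $r_*\le r_*(\ell)$.

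Fix $\ell$ so that the right-hand side of \eqref{tail} is at most $c_*r_*/4$, and then fix $r_*$. Being $\ell$-free is an open condition on finitely many coordinates of the orbit. By (M3), its probability stays above $c_*r_*/2$ for all $m$ if $\ve_0$ is small. Take $p_0=c_*r_*/4$.
\end{proof}

\begin{lemma}[Concentration]\label{conc}
Let $0<p'<p$. Attach to each of $L$ consecutive sites on a lattice line an event of $\mu^m$-probability at least $p$, depending on the coordinates within distance $2\sqrt L$ of that site. Then at least $p'L$ of these events occur, except with probability $Ce^{-c\sqrt L}$, where $C$ and $c$ depend on $p-p'$ but not on $m$.
\end{lemma}

\begin{proof}
Apply (M2) with $\ell=\lfloor\sqrt L\rfloor$. Under the approximating measure, the events split into $O(\sqrt L)$ arithmetic progressions, each consisting of independent events. Apply Hoeffding's inequality to each progression.
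\end{proof}

Combining Lemmas~\ref{pos} and \ref{conc} with \eqref{tail}, for $\ell=\lfloor\sqrt L\rfloor$, we obtain the following. For each $l\in[1,\tau]$ and each row of $L$ consecutive sites $k$,
\begin{equation}\label{row}
\bP\bigl(\text{fewer than $p_0L/2$ of the points $(k,l)$ are free}\bigr)\le Ce^{-c\sqrt L}\,.
\end{equation}
This holds for the ordinary orbit, and also for the modified orbit if the row is at distance at least $L$ from $0$.

In the next two subsections, $L$ is an integer such that
\begin{equation}\label{L}
L\ge c|\log r|\qquad\text{and}\qquad(\ve/2d)^{3dL}\ge r^{1/80}\,,
\end{equation}
and $Q$ is the cube of sites $(2L,3L]^d$. For small $r$, the $\tau$-neighbourhood of $Q$ is contained in $B$.

\subsection{The case $d\ge2$}

Here $\tau=1$ suffices. We first improve the probability in \eqref{row} by a multiscale argument. Let $M=2^{14}$ and $L_n=L_0M^n$. Call a cube of side $L_n$ \emph{rich} if it contains at least $M^{3n/2}$ sites $k$ such that $(k,1)$ is $L_n$-free for the ordinary orbit. Let $q_n$ be the supremum over $m$ of the probability that such a cube is not rich. By \eqref{row}, $q_0\to0$ as $L_0\to\infty$.

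A cube of side $L_{n+1}$ contains $(M/8)^2\ge M^{3/2}+2M$ cubes of side $L_n$ at mutual distances larger than $6L_n$. If it is not rich, then either it contains a point which is $L_n$-free but not free, or at least $2M$ of the small cubes are not rich. By \eqref{tail} and (M2),
\[
q_{n+1}\le C_3\bigl(q_n^{2M}+e^{-c_3L_n}\bigr)\,,
\]
with $C_3\ge1$ and $c_3>0$ independent of $L_0$. Set $\kappa=\log(2C_3)$. Choose $L_0$ so large that $q_0\le e^{-\kappa}$ and $c_3L_0\ge2\kappa M$. Induction then gives $q_n\le e^{-\kappa M^n}$.

Let $L$ be the largest $L_n$ satisfying the second inequality in \eqref{L}. Let $\GG$ be the set of modified orbits with $|v-c_1|\le1/2$ which have at least $(L/L_0)^{3/2}$ free points in $\mathcal Q=Q\times\{1\}$. By the bound on $q_n$ and by \eqref{tail}, we have $\bP(\GG^c)\le Ce^{-cL}$. This is claim (i).

For $k\in Q$, we have $\xi_k=g(x_k(1))\,b_{k0}$, so $|\xi_k|\ge cr^{1/80}$ by \eqref{blow} and \eqref{L}. If $|\xi-\zeta(Z)|_B\le r^{1/40}$, then $\xi_k$ and $\zeta_k(Z)$ have the same sign, and this determines the itinerary on $\mathcal Q$. By Lemma~\ref{flip}, the event in (ii) has measure at most $2(1+\beta)^{-(L/L_0)^{3/2}}$, which is less than $r^{10}$ for small $r$. \qed

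\subsection{The case $d=1$}

Now a single time layer only carries $O(L)$ signs, and we must use many layers. Let $L$ be the largest integer satisfying the second inequality in \eqref{L}. Fix $\tau$ so that, for small $r$,
\begin{equation}\label{tau}
2(1+\beta)^{-p_0\tau L/4}\le r^{10}\,.
\end{equation}
Write $g_k(l)=g(x_k(l))$. Define $\xi(1)=be_0$ and $\xi(l+1)=b\,\bg(x(l))\,\xi(l)$, so that $\xi=\bg(x(\tau))\xi(\tau)$. We shall show that $k\mapsto(-1)^k\xi_k(l)$ rarely changes sign. This will let us decode the layers one after the other.

Say that $(k,l)$ is \emph{$(R,M,\vartheta)$-dispersed} if each interval of length $R$ contains the sum $S_n=\sum_{i=1}^ng_{k+i}(l)$ for at most $\vartheta M$ values of $n\in[1,M]$.

\begin{lemma}[Dispersion]\label{disp}
If $\ve_0$ is small, then for all $R,\vartheta>0$ there is $M\ge2$ such that, for the ordinary orbit and all $m$, each point is $(R,M,\vartheta)$-dispersed with probability at least $1-\vartheta$.
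\end{lemma}

\begin{proof}
At $a=0$, the $g(x_k)$ are independent under $\mu^m$. Their variance is bounded below uniformly in $m$, since $g$ jumps at $0$ and the densities are bounded below near $0$. By (M2), the covariance of $g(x_0)$ and $g(x_k)$ is $O(\theta^{|k|/2})$, uniformly on $\overline U$. Together with (M3), this gives $\Var S_n\ge cn$ for all $m$, if $\ve_0$ is small.

By the Berry--Esseen theorem of Chen and Shao \cite[Theorem~2.6]{CS}, the distribution function of a sum $S_n$ of $n$ random variables which are $\ell$-dependent and bounded by $1$ is within $C(\ell+1)^2n/(\Var S_n)^{3/2}$ of the Gaussian one with the same mean and variance. Using (M2) with $\ell=\lfloor n^{1/8}\rfloor$, we get $\sup_m\bP(|S_n|\le R)\to0$ as $n\to\infty$. If a point is not dispersed, then $|S_n-S_{n'}|\le R$ for at least $(\vartheta M)^2$ pairs $n,n'\in[1,M]$. The expected number of such pairs is $o(M^2)$, and Markov's inequality concludes.
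\end{proof}

\emph{Flat points.} Extend the $g_k(l)$ periodically to $\bZ$. The vectors $\xi(l)$ are the periodisations of the vectors given by the same recursion on $\bZ$. By \eqref{pk}, the difference on $B$ is $O(e^{-N})$. This is less than $r$ for $N\ge N(r)$, so we may compute on $\bZ$. There,
\[
b_{jk}=b_0(-\varrho)^{|j-k|}\,,\qquad\text{where }\ \tfrac\ve2(\varrho+\varrho^{-1})=1-\ve\,,\quad\tfrac\ve2<\varrho\le\tfrac14\,,\quad1\le b_0\le2\,.
\]
Put $\psi_k(l)=(-\varrho)^{-k}\xi_k(l)$. Then $\psi_k(1)=b_0$ for $k\ge0$, and the recursion gives
\begin{equation}\label{rec}
\psi_k(l+1)-\psi_{k-1}(l+1)=b_0(1-\varrho^2)\sum_{i\ge0}\varrho^{2i}g_{k+i}(l)\,\psi_{k+i}(l)\,.
\end{equation}
Call $(k,l)$ \emph{$\kappa$-flat} if
\[
|\psi_k(l)|\ge1\qquad\text{and}\qquad|\psi_{k+i}(l)-\psi_k(l)|\le\kappa\,2^i|\psi_k(l)|\,,\quad\forall i\ge1\,.
\]
If $\kappa\le1/4$, this implies that $\psi_k(l)$ and $\psi_{k+1}(l)$ have the same sign.

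Suppose that $(k,l)$ is $2^{-M}$-flat, and let $1\le n\le M$. Summing \eqref{rec}, we find, with absolute constants,
\begin{align*}
\psi_{k+n}(l+1)&=\psi_k(l+1)+b_0\,\psi_k(l)\,\bigl(S_n+O(1)\bigr)\,,\\
|\psi_{k+n+i}(l+1)-\psi_{k+n}(l+1)|&\le C2^i|\psi_k(l)|\,,\qquad\forall i\ge1\,.
\end{align*}
Let $\kappa\le1$. By the second line, $(k+n,l+1)$ is $\kappa$-flat as soon as $|\psi_{k+n}(l+1)|\ge C|\psi_k(l)|/\kappa$. By the first line, this can only fail if $S_n$ lies in a certain interval, whose length $R(\kappa)$ does not depend on $M$. We have shown:

\smallskip
\noindent$(*)$ \emph{If $(k,l)$ is $2^{-M}$-flat and $(R(\kappa),M,\vartheta)$-dispersed, then $(k+n,l+1)$ is $\kappa$-flat for all but at most $\vartheta M$ values of $n\in[1,M]$.}
\smallskip

\emph{The set $\GG$.} Choose $\vartheta>0$ so small that, for large $L$,
\begin{equation}\label{count}
2\sum_{i\le4\tau\vartheta L}\binom Li4^i\le(1+\beta)^{p_0L/4}\,.
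\end{equation}
Set $\kappa_\tau=1/4$. For $l=\tau-1,\dots,1$, let $M_l$ be given by Lemma~\ref{disp} for $R(\kappa_{l+1})$ and $\vartheta$, and set $\kappa_l=2^{-M_l}$. These numbers do not depend on $r$. In layer $l$, the words flat and dispersed now refer to $\kappa_l$ and to $(R(\kappa_{l+1}),M_l,\vartheta)$.

Let $\GG$ be the set of modified orbits with $|v-c_1|\le1/2$ such that $Q\times\{l\}$ contains at least $p_0L/2$ free points for each $1\le l\le\tau$, and at most $2\vartheta L$ points which are not dispersed for each $1\le l<\tau$. Claim (i) follows from \eqref{row} and Lemmas~\ref{conc} and \ref{disp}.

For an orbit in $\GG$, let $n_l$ be the number of points of $Q\times\{l\}$ which are not flat. We have $n_1=0$. Count the pairs $(k,n)\in Q\times[1,M_l]$ such that $(k+n,l+1)$ is not flat. By $(*)$,
\[
M_l(n_{l+1}-M_l)\le M_l(n_l+2\vartheta L)+\vartheta M_lL\,.
\]
For small $r$ this gives $n_{l+1}\le n_l+4\vartheta L$, so that $n_l\le4\tau\vartheta L$ for all $l$.

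\emph{Decoding.} Define the \emph{record} of layer $l$ to consist of the set of points of $Q\times\{l\}$ which are not flat, the itinerary at these points, and the sign of $\psi(l)$ on each maximal run of flat points. By \eqref{count}, at most $(1+\beta)^{p_0\tau L/4}$ sequences of $\tau$ records occur in $\GG$.

We claim that an orbit in $\GG$ with $|\xi-\zeta(Z)|_B\le r^{1/40}$ is determined by its records, by $(Z,v_0)$, and by its itinerary outside $\mathcal Q=Q\times[1,\tau]$. Suppose that we know $Fx(l)$, and that we know $\bg(x(l))\xi(l)$ on the $l$-neighbourhood of $Q$ up to an error $O(r^{1/40})$. This is the case for $l=\tau$. At a flat point of $Q\times\{l\}$,
\[
|g_k(l)\,\xi_k(l)|\ge c\varrho^{3L}\ge cr^{1/80}\,,
\]
so we know the sign of this product. The record gives the sign of $\xi_k(l)$, and we deduce $\omega_k(l)$. We thus know the whole itinerary at time $l$, and hence $x(l)$. If $l\ge2$, we then know $Fx(l-1)=b\,x(l)$, and we know $\bg(x(l-1))\xi(l-1)=A\xi(l)$ on the $(l-1)$-neighbourhood of $Q$ up to an error $O(r^{1/40})$. The claim follows by induction.

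By Lemma~\ref{flip}, each orbit in $\GG$ has conditional probability at most $(1+\beta)^{-p_0\tau L/2}$, given $(Z,v_0)$ and the itinerary outside $\mathcal Q$. Multiplying by the number of sequences of records and using \eqref{tau}, we obtain claim (ii). \qed

\appendix

\section{Proof of the Lasota--Yorke and mixing estimates (Lemma~\ref{mix})}\label{App}

In this appendix $\rho\in BV$ is arbitrary, and constants are uniform on $\overline U$.

Let $u_n$ be the largest of the masses of the measures $\bar\nu_j(\LL^n\rho)$. Apply \eqref{trace} with $r=r_0$, followed by \eqref{gradE} and \eqref{ret}. This gives
\[
u_n\le C\|\rho\|_1+\lambda^{-n}\|\rho\|+\sum_{k=1}^n\pi_ku_{n-k}\,.
\]
Choose $\theta\in(\lambda^{-1},1)$ with $\sum_k\pi_k\theta^{-k}<1$. By induction, $u_n\le C\theta^n\|\rho\|+C\|\rho\|_1$. Inserting this in \eqref{gradE}, with $E=\bR^\Lambda$, proves \eqref{LY}.

For \eqref{dec}, we follow the decoupling argument of Keller and Liverani \cite{KL}. Fix a site $j$. Let $T'$ be obtained from $T$ by deleting the bonds at $j$ and by using $f_0$ at that site, and let $\LL'$ be its transfer operator. Join $T'$ to $T$ by maps $T^{(s)}=A^{(s)}F^{(s)}$, $0\le s\le1$, in which these bonds have strength $s\ve$ and the map at $j$ is $f_{st}$. The vector field $X=(DT^{(s)})^{-1}\partial_sT^{(s)}$ has components $X_i=g_i(x_i)w_i$, where $g_i$ is the reciprocal of the derivative of the map at site $i$, and $\sum_i\|w_i\|_{\Lip}\le C\ve_0$. For smooth $G$, integration by parts and \eqref{leib} give
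\[
\Bigl|\partial_s\int(G\circ T^{(s)})\,\rho\,\D x\Bigr|\le\sup|G|\sum_i|\partial_i(X_i\rho)|(\bR^\Lambda)\le C\ve_0\sup|G|\,\|\rho\|\,.
\]
So $\|(\LL-\LL')\rho\|_1\le C\ve_0\|\rho\|$. Telescoping and using \eqref{LY}, we get $\|(\LL^n-\LL'^n)\rho\|_1\le Cn\ve_0\|\rho\|$.

Let $BV_j$ be the set of $\rho\in BV$ with $\int\rho\,\D x_j=0$. Since $T'$ is the product of $f_0$ with a map of the other coordinates, the spectral gap of $f_0$ gives $\|\LL'^n\rho\|_1\le C\theta^n\|\rho\|$ on $BV_j$, after increasing $\theta$. Applying \eqref{LY} twice, we find
\begin{equation}\label{contr}
\|\LL^{2n}\rho\|\le C(\theta^n+n\ve_0)\|\rho\|\,,\qquad\forall\rho\in BV_j\,.
\end{equation}

Set $\Pi_k\rho=h(x_k)\int\rho\,\D x_k$ and $\Pi_E=\prod_{k\in E}\Pi_k$ for $E\subset\Lambda$. The operators $\Pi_E$ are bounded on $BV$, uniformly in $E$. By telescoping, $\rho-\Pi_E\rho$ is a sum of $|E|$ functions, each lying in some $BV_k$ and having norm at most $C\|\rho\|$. If $\rho\in BV_j$ and $E$ is the ball of radius $2n$ around $j$, then $\Pi_E\LL^{2n}\rho=0$.

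Let $\Upsilon_l$ be the largest of the norms of the operators $\LL^l\colon BV_j\to BV$. By \eqref{contr} and the above decomposition,
\[
\Upsilon_{l+2n}\le Cn^d(\theta^n+n\ve_0)\,\Upsilon_l\,.
\]
Choose $n$, and then $\ve_0$, so that the factor is at most $1/2$. Then $\Upsilon_l$ decays exponentially.

Finally, let $\int\rho=0$, let $G$ depend on the coordinates in $V$, and let $E$ be the $l$-neighbourhood of $V$. Then $\int(G\circ T^l)\,\Pi_E\rho\,\D x=0$, so that
\[
\Bigl|\int(G\circ T^l)\,\rho\,\D x\Bigr|\le C|E|\,\Upsilon_l\sup|G|\,\|\rho\|\,.
\]
Since $|E|\le(2l+1)^d|V|$, this proves \eqref{dec}, after increasing $\theta$ once more. \qed

\end{document}
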